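\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{enumerate,amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Ic{\mathcal{I}}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\ind{\mathbf{1}}
\def\chif{\chi_{\mathrm{frac}}}
\DeclareMathOperator{\VP}{VP}
\DeclareMathOperator{\dist}{dist}

\title[K\"orner's entropy of random regular graphs]{K\"orner's entropy and the fractional chromatic number of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harangi, Niu and Bai extended K\"orner's graph entropy to graphons and to measurable set systems. In this paper we turn to sparse graph limits and determine the entropy in their basic example. For every fixed $d\geq 3$, the entropy of a random $d$-regular graph converges to $\log(1/\alpha_d)$, where $\alpha_d$ is the limiting independence ratio. The fractional chromatic number is $1/\alpha_d+o(1)$, unless a shortest odd cycle forces a larger value. This exception can only occur for $d\leq 7$.

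Both results come from a general property of random regular graphs: every vertex coloring has a copy, with almost the same local statistics, that is almost independent of any other given coloring. It follows that typical processes are closed under independent products and that their numbers of models multiply. The proof establishes disorder chaos for every isomorphism-invariant random coloring, at every fixed degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a graph on $n$ vertices and let $\pi$ be a probability distribution on its vertex set. Think of the vertices as the letters of a memoryless source, and of the edges as the pairs of letters that must not be confused. K\"orner's \emph{graph entropy} $H(G,\pi)$ is the least rate at which such a source can be encoded \cite{korner}. Csisz\'ar, K\"orner, Lov\'asz, Marton and Simonyi \cite{splitting} showed that
\begin{equation}\label{eq:vp}
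H(G,\pi)=\min_{a\in\VP(G)}\ \sum_v -\pi(v)\log a_v ,
\end{equation}
where $\VP(G)$ is the convex hull of the indicator functions of the independent sets. Thus $a\in\VP(G)$ lists the probabilities with which a random independent set contains the individual vertices.

We write $H(G)$ when $\pi$ is uniform. The \emph{fractional chromatic number} is given by $1/\chif(G)=\max_{a\in \VP(G)}\min_v a_v$, and it satisfies $\log\chif(G)=\max_\pi H(G,\pi)$; see \cite{survey}. Together with Jensen's inequality this yields
\begin{equation}\label{eq:chain}
\log\frac{n}{\alpha(G)}\ \leq\ H(G)\ \leq\ \log\chif(G),
\end{equation}
where $\alpha(G)$ is the independence number. For a vertex-transitive graph the three quantities agree, because a random automorphism spreads a largest independent set evenly over the vertices.

\subsection{Entropy and graph limits}
Harangi, Niu and Bai \cite{hnb} defined entropy for graphons, and more generally for any system $\Ic$ of measurable sets in a probability space. They bounded it by the analog of \eqref{eq:vp} and by a dual problem, and they related it to the fractional chromatic number. Their framework also accommodates \emph{graphings}, the limits of bounded-degree graphs \cite{hls}: one takes for $\Ic$ the measurable independent sets.

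The central example of the sparse theory is the uniformly random $d$-regular graph $G_{n,d}$, with $d\geq3$ fixed and $n\to\infty$. Bayati, Gamarnik and Tetali \cite{bgt} proved that $\alpha(G_{n,d})/n$ converges in probability to a constant $\alpha_d$, which Ding, Sly and Sun \cite{dss} computed for all large $d$. The size of a largest independent set does not determine the entropy, however. We also need to know \emph{where} the large independent sets lie. With high probability $G_{n,d}$ has no nontrivial automorphism. The fact that almost all vertices look alike locally does not help either: in the disjoint union of a bipartite and a random $d$-regular graph of the same order, the two sides of \eqref{eq:chain} are far apart for large $d$.

\subsection{The entropy and the fractional chromatic number}
Our first result says that the large independent sets of $G_{n,d}$ are nevertheless spread as evenly as they can be.

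\begin{introthm}\label{thm:main}
Fix $d\geq3$, let $G=G_{n,d}$, and let $g$ be the length of a shortest odd cycle in $G$. The following hold in probability as $n\to\infty$.
\begin{enumerate}[(i)]
\item $H(G)\to\log(1/\alpha_d)$.
\item $\displaystyle \chif(G)-\max\Big\{\frac1{\alpha_d},\ 2+\frac2{g-1}\Big\}\to0$.
\end{enumerate}
In particular, $\chif(G)\to1/\alpha_d$ for every $d\geq8$.
\end{introthm}

The second term in (ii) is the fractional chromatic number of the $g$-cycle, read as $2$ if $G$ is bipartite. The limit law of $g$ follows from the Poisson law for short cycles \cite{wormald}, so (ii) gives the limit law of $\chif(G)$ for $3\leq d\leq7$ as well. Part (i) carries over to every graphing that arises as a limit, with entropy understood as in \cite{hnb}; see Corollary \ref{cor:graphing}. The theorem does not evaluate $\alpha_d$, but with \cite{dss} it gives explicit values for all large $d$.

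\subsection{Independent copies of colorings}
Theorem \ref{thm:main} is a consequence of a statement that has nothing to do with independent sets. Let $T_r$ be the ball of radius $r$ in the $d$-regular tree. For a coloring $x\colon V(G)\to A$, which need not be proper, let $\mu_r(x)$ be the distribution of the color pattern seen on a random copy of $T_r$ in $G$. Two colorings $x,y$ form a coloring $(x,y)$ by pairs. We write $\|\cdot\|$ for the $\ell_1$ norm.

\begin{introthm}\label{thm:copies}
Fix $d\geq3$, $r\geq0$, $\delta>0$ and finite sets $A,B$. With high probability $G_{n,d}$ has the following property. For all colorings $x$ with values in $A$ and $y$ with values in $B$, there is a coloring $x'$ with values in $A$ such that
\[ \big\|\mu_r(x',y)-\mu_r(x)\otimes\mu_r(y)\big\|\leq\delta . \]
\end{introthm}

So $x'$ looks like $x$ locally, but it is unrelated to $y$. Taking $y=x$, we see that no locally defined structure in $G_{n,d}$, optimal or not, is tied to particular vertices. Theorem \ref{thm:count} adds that such copies $x'$ are essentially as numerous as all the colorings that resemble $x$.

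The copy is found by rewiring a small fraction of the edges at random and choosing, on the new graph, a random coloring that resembles $x$. The main work is to show that this choice has lost all correlation with $y$. This is a form of \emph{disorder chaos}. We prove it for every isomorphism-invariant way of choosing a coloring (Theorem \ref{thm:chaos}).

\subsection{Related results in the literature}
Upper bounds on $\chif(G_{n,d})$ have come from two sources. One is the chromatic number. It equals $1/\alpha_d$ up to a factor tending to $1$ as $d\to\infty$, but the difference is of order $d/\log^2d$ \cite{fl,ceh}. The other is local algorithms, which treat all vertices alike; see for example \cite{kkv}. Bernshteyn \cite{bernshteyn} proved the counterpart of Theorem \ref{thm:main}(ii) in that setting: the Borel fractional chromatic number of a Bernoulli shift graph is the reciprocal of its measurable independence ratio. For large $d$, however, local algorithms reach only about half of $\alpha_d$ \cite{rv}. We are not aware of any $d$ for which the limit in Theorem \ref{thm:main} was known.

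Limits of the statistics $\mu_r(x)$ are the \emph{typical processes} of Backhausz and Szegedy \cite{bs}; see also \cite{bbs}. Counting the colorings with given statistics leads to sofic entropy, which Austin \cite{austin} showed to be non-additive under products in general.

Two ideas in our proof come from spin glass theory. Chatterjee \cite{chatterjee} used small perturbations to produce many distant near-optimal states, and he deduced chaos under small noise from decorrelation under large noise by spectral interpolation. Symmetries of the disorder have been used to prove chaos by Eldan \cite{eldan} and by Chen, Kim and Sen \cite{cks}, whose results include diluted models with random couplings. Chen and Panchenko \cite{cp} treated diluted models of large connectivity. In our setting the graph is the only disorder, its degree is fixed, and nothing is assumed about the model. The symmetry we use is that of the small clusters left behind by heavy rewiring.

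\subsection*{Outline of the paper}
Section \ref{sec:defs} gives the definitions and states the chaos theorem and the counting form of Theorem \ref{thm:copies}. These are proved in Sections \ref{sec:chaos} and \ref{sec:copies}. Theorem \ref{thm:main} is deduced in Section \ref{sec:frac}. Section \ref{sec:examples} contains the applications to graphings, typical processes and Gibbs measures.

\section{Rigorous definitions and statements}\label{sec:defs}

Throughout, $d\geq3$ is fixed, $dn$ is even, and logarithms are natural. Constants in $O(\cdot)$ may depend on $d$ and on the other fixed parameters, but never on $n$.

\subsection{The pairing model}
Let $\Lambda=[n]\times[d]$ be the set of \emph{half-edges}, and put $N=dn$. A \emph{pairing} $M$ is a partition of $\Lambda$ into pairs. It defines a $d$-regular multigraph $G(M)$ on $[n]$. We use two standard facts about a uniformly random $M$; see \cite{wormald}.
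\begin{enumerate}[(P1)]
\item $G(M)$ is simple with probability bounded away from $0$. Conditioned on this event it is distributed as $G_{n,d}$.
\item For fixed $R$, the expected number of vertices whose ball of radius $R$ does not induce a tree is $O(1)$.
\end{enumerate}
By (P1), a property that holds with high probability for $G(M)$ also does so for $G_{n,d}$.

\subsection{Local statistics}
Fix $r\geq0$. Let $|T_r|$ be the number of vertices of $T_r$, and let $\kappa$ be the number of its automorphisms.

\begin{definition}
A \emph{frame} of $M$ is an injective map $\iota\colon V(T_r)\to[n]$ that takes adjacent vertices to adjacent vertices of $G(M)$. Its \emph{center} is the image of the root. Let $\Phi(M)$ be the set of frames. The \emph{local statistics} of a coloring $x\colon[n]\to A$ are
\[ \mu_r(M,x)(\xi)=\frac1{\kappa n}\,\big|\{\iota\in\Phi(M):\ x\circ\iota=\xi\}\big|,\qquad \xi\in A^{V(T_r)} . \]
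We omit $M$ when it is clear from the context.
\end{definition}

Every vertex is the center of at most $\kappa$ frames, and of exactly $\kappa$ if its ball of radius $r$ induces a tree. Hence
\begin{equation}\label{eq:frames}
|\Phi(M)|\leq\kappa n,\qquad \E\big(\kappa n-|\Phi(M)|\big)=O(1),
\end{equation}
and every vertex lies in the image of at most $\kappa|T_r|$ frames. In particular, $\mu_r(M,x)$ has total mass at most $1$, and this mass tends to $1$ in probability.

\subsection{Chaos}
The symmetric group $S_\Lambda$ acts on pairings. Let $\Gamma\leq S_\Lambda$ be the subgroup that preserves the partition of the half-edges into vertices. It also acts on $[n]$, and hence on colorings and frames.

\begin{definition}
A \emph{rule} $\nu$ assigns to each pairing $M$ a probability distribution $\nu_M$ on the colorings $[n]\to A$. It is \emph{invariant} if $\nu_{\phi M}(\phi x)=\nu_M(x)$ for all $\phi\in\Gamma$ and all $M,x$.
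\end{definition}

Every Gibbs measure that is defined in terms of the graph is an invariant rule. So is the uniform distribution on the optimal solutions of a problem defined in terms of the graph.

\begin{definition}
Let $\eps>0$. The \emph{$\eps$-perturbation} $M'$ of $M$ is obtained by performing a Poisson$(\eps N)$ number of independent steps. In each step we choose $e,e'\in\Lambda$ independently and uniformly and apply the transposition $(e\,e')$, which is the identity if $e=e'$.
\end{definition}

Given $M$, $M'$ and colorings $x,y$ with values in $A,B$, we measure the dependence between $x$ and $y$ on the surviving frames by
\[ D(M,M',x,y)=\frac1{\kappa n}\sum_{\xi,\zeta}\bigg|\sum_{\substack{\iota\in\Phi(M)\cap\Phi(M')\\ y\circ\iota=\zeta}}\Big(\ind_{\{x\circ\iota=\xi\}}-\mu_r(M',x)(\xi)\Big)\bigg| , \]
where $\xi\in A^{V(T_r)}$ and $\zeta\in B^{V(T_r)}$. For $r=0$ this is simply $\|\mu_0(x,y)-\mu_0(x)\otimes\mu_0(y)\|$.

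\begin{theorem}\label{thm:chaos}
Fix $r\geq0$, $\eps>0$ and finite sets $A,B$. Let $\nu$ be an invariant rule. Let $M$ be uniform, let $M'$ be its $\eps$-perturbation, and given $(M,M')$ let $X$ have distribution $\nu_{M'}$. Then
\[ \E\ \max_{y\colon[n]\to B}\ \E\big[D(M,M',X,y)\,\big|\,M\big]\longrightarrow0\qquad(n\to\infty), \]
uniformly in $\nu$.
\end{theorem}

Note that $y$ may depend on $M$ in an arbitrary way.

\subsection{Counting the copies}
The following statement contains Theorem \ref{thm:copies}, because $z=x$ is always counted on its right-hand side.

\begin{theorem}\label{thm:count}
Fix $r\geq0$, $\eta>0$ and finite sets $A,B$. With high probability $M$ is such that for all $x\colon[n]\to A$ and $y\colon[n]\to B$ we have
\[ \big|\{x':\ \|\mu_r(x',y)-\mu_r(x)\otimes\mu_r(y)\|\leq7\eta\}\big|\ \geq\ \frac12\,\big|\{z:\ \|\mu_r(z)-\mu_r(x)\|\leq\eta\}\big| . \]
\end{theorem}

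\section{Proof of the chaos theorem}\label{sec:chaos}

The proof has three steps.
\begin{itemize}
\item Light rewiring can be compared spectrally with a much heavier rewiring, which keeps only a subcritical part of the graph.
\item After heavy rewiring, a vertex retains nothing but the shape of its small cluster. Many clusters have the same shape, and an invariant rule cannot tell them apart.
\item Applied to pairs of frames, these two facts give a second moment bound for $D$.
\end{itemize}

\subsection{Comparing two kinds of noise}
Let $F\subseteq\Lambda$ contain each half-edge independently with probability $1-1/d$. In the group algebra of $S_\Lambda$ define
\[ K=\frac1{N^2}\sum_{e,e'\in\Lambda}(e\,e'),\qquad P_\eps=e^{-\eps N(1-K)},\qquad \Pi_F=\frac1{|F|!}\sum_{\sigma\in S_F}\sigma,\qquad Q=\E\,\Pi_F . \]
On functions of pairings we have $(P_\eps f)(M)=\E[f(M')\mid M]$. In every orthogonal representation, $\Pi_F$ acts as an orthogonal projection. We write $\|\cdot\|_2$ for Hilbert space norms.

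\begin{lemma}\label{lem:compare}
Let $\theta=\min\{1,\,2\eps/\log d\}$. Every vector $f$ in a finite-dimensional orthogonal representation of $S_\Lambda$ satisfies
\[ \|P_\eps f\|_2^2\ \leq\ \langle f,Qf\rangle^{\theta}\,\|f\|_2^{2(1-\theta)} . \]
\end{lemma}
\begin{proof}
Both $P_\eps$ and $Q$ are central. They therefore act as scalars $p_\la$ and $q_\la$ on the irreducible representation $V_\la$ indexed by a partition $\la$ of $N$. Put $j=N-\la_1$.

By the formula of Frobenius (see \cite{ds}), the sum of all $\binom N2$ transpositions acts on $V_\la$ as the scalar
\[ c(\la)=\sum_i\sum_{k=1}^{\la_i}(k-i)\ \leq\ \sum_i\frac{\la_i(\la_i-1)}2\ \leq\ \frac{N(\la_1-1)}2 . \]
So $K$ acts as $(N+2c(\la))/N^2\leq1-j/N$, and $0<p_\la\leq e^{-\eps j}$.

By Young's rule \cite{sagan}, $V_\la$ contains a unit vector $w$ that is fixed by $S_L$ for some $L\subseteq\Lambda$ with $|L|=\la_1$. Hence
\[ q_\la=\E\,\|\Pi_Fw\|_2^2\ \geq\ \P(F\subseteq L)=d^{-j} . \]
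It follows that $p_\la^2\leq q_\la^\theta$. Decompose $f=\sum_\la f_\la$ into isotypic components. Then $\|P_\eps f\|_2^2\leq\sum_\la q_\la^\theta\|f_\la\|_2^2$, and H\"older's inequality finishes the proof.
\end{proof}

\subsection{Heavy rewiring}
Let $\mathcal W$ be the set of ordered pairs of injective maps $V(T_r)\to[n]$ with disjoint images. We call $\omega\in\mathcal W$ a \emph{double frame} of $M$ if both maps are frames of $M$. The set $\Phi_2(M)$ of double frames has at most $\kappa^2n^2$ elements. Inner products of functions of $M$ refer to the uniform distribution.

\begin{lemma}\label{lem:heavy}
Fix a constant $C$. Suppose that the real functions $f_\omega(M)$, $\omega\in\mathcal W$, satisfy
\begin{enumerate}[(a)]
\item $|f_\omega(M)|\leq1$, and $f_\omega(M)=0$ unless $\omega\in\Phi_2(M)$;
\item $f_{\phi\omega}(\phi M)=f_\omega(M)$ for all $\phi\in\Gamma$;
\item $\E\,\big|\sum_\omega f_\omega(M)\big|\leq Cn$.
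\end{enumerate}
Then $\sum_\omega\langle f_\omega,Qf_\omega\rangle=o(n^2)$, uniformly over all such families.
\end{lemma}
\begin{proof}
Let $M$ and $F$ be independent, and put $m_\omega=(\Pi_Ff_\omega)(M)$. Then $|m_\omega|\leq1$, and the quantity to be bounded is
\begin{equation}\label{eq:target}
\E\sum_{\omega\in\Phi_2(M)}f_\omega(M)\,m_\omega .
\end{equation}
Call a pair of $M$ \emph{kept} if it is disjoint from $F$. Let $M_F$ be the set of kept pairs, viewed also as a subgraph of $G(M)$.

Two pairings with the same kept pairs lie in the same $S_F$-orbit. Indeed, in both pairings the half-edges outside $F$ that are not in kept pairs have their partners in $F$, and the rest of $F$ is paired within itself. So a permutation of $F$ can take partners to partners and pairs to pairs. Consequently $m_\omega$ depends on $(F,M)$ only through $(F,M_F)$.

Fix $R>r$. Call $\omega\in\Phi_2(M)$ \emph{clean} if the balls of radius $R$ around its two centers are disjoint and induce trees. This is a property of $M$ and $\omega$ alone. By (P2), the expected number of double frames that are not clean is $O(n)$, so they contribute $O(n)$ to \eqref{eq:target}. We divide the clean ones into three classes.

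\smallskip
\emph{Class 1: an edge of one of the two frames is not kept.} Let $u,v$ be its endpoints. For $\sigma\in S_F$, the pairing $\sigma M$ has the same kept pairs as $M$. So $f_\omega(\sigma M)\neq0$ requires $\sigma M$ to contain a pair $\{e,e'\}$ that joins $u$ to $v$ and meets $F$, say with $e\in F$. There are at most $d^2$ candidates for this pair. For uniform $\sigma$, given $\sigma^{-1}e'$, the half-edge $\sigma^{-1}e$ is uniform on a set of at least $|F|-1$ elements. Hence $|m_\omega|\leq d^2/(|F|-1)$ when $|F|\geq2$. Since $|F|\geq N/2$ except with exponentially small probability, this class contributes $O(n)$.

\smallskip
\emph{Class 2: $\omega$ is not in Class 1, and a kept path of length $R$ starts at one of its centers.} At most $d^R$ paths of length $R$ start at a given vertex, and each is kept with probability $d^{-2R}$. This class therefore contributes at most $2d^{-R}\kappa^2n^2$ in absolute value.

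\smallskip
\emph{Class 3: all remaining clean double frames.} Mark each vertex with the number of its half-edges in $F$. The two frames of $\omega$ lie in two distinct components of $M_F$, and these are trees contained in the balls of radius $R-1$ around the centers. The \emph{type} of $\omega$ is the isomorphism class of these two marked trees together with the two frames in them. The number of possible types is bounded in terms of $d$ and $R$.

Suppose that $\omega$ and $\omega'$ have the same type. The isomorphism between their components extends to a permutation of all components of $M_F$ that takes each to an isomorphic marked graph. Since marks are preserved, we can lift it to the half-edges. We obtain $\phi\in\Gamma$ with $\phi F=F$, $\phi M_F=M_F$ and $\phi\omega=\omega'$. As $\phi$ normalizes $S_F$, condition (b) gives
\[ m_{\omega'}=(\Pi_Ff_{\phi\omega})(M)=(\Pi_Ff_\omega)(\phi^{-1}M)=m_\omega . \]
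The last step holds because $\phi^{-1}M$ and $M$ have the same kept pairs.

Thus $m_\omega$ is constant on each type. Class 3 therefore contributes at most $\sum_\tau\E|S_\tau|$ in absolute value, where
\[ S_\tau=\sum_{\omega\text{ clean}}f_\omega(M)\,\ind_{\{\omega\text{ is in Class 3 and has type }\tau\}} . \]
Condition on $M$. The event in the indicator depends only on the restriction of $F$ to the half-edges at the vertices of the two balls of radius $R$. Each ball is a copy of $T_R$ extending the given copy of $T_r$. So the event has a probability $p_\tau$ that depends neither on $\omega$ nor on $M$, and
\[ \E[S_\tau\mid M]=p_\tau\sum_{\omega\text{ clean}}f_\omega(M) . \]
By (c) and our bound on the double frames that are not clean, the expected absolute value of this expression is $O(n)$. Moreover, the balls of a double frame meet those of only $O(n)$ others, so the conditional variance of $S_\tau$ is $O(n^3)$. Hence $\E|S_\tau|=O(n^{3/2})$.

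\smallskip
Altogether, \eqref{eq:target} is at most $2d^{-R}\kappa^2n^2+O(n^{3/2})$, where the implied constant depends on $R$. We let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:chaos}}
Fix a pattern $\xi\in A^{V(T_r)}$. For an injective map $\iota\colon V(T_r)\to[n]$, and for $\omega=(\iota_1,\iota_2)\in\mathcal W$, put
\begin{align*}
u_\iota(M,x)&=\ind_{\{\iota\in\Phi(M)\}}\Big(\ind_{\{x\circ\iota=\xi\}}-\mu_r(M,x)(\xi)\Big),\\
f_\omega(M)&=\sum_x\nu_M(x)\,u_{\iota_1}(M,x)\,u_{\iota_2}(M,x).
\end{align*}
Conditions (a) and (b) of Lemma \ref{lem:heavy} are clear. For (c), note that
\[ \sum_\iota u_\iota(M,x)=\big(\kappa n-|\Phi(M)|\big)\,\mu_r(M,x)(\xi) , \]
and that only $O(n)$ pairs of frames have intersecting images. Hence
\[ \Big|\sum_\omega f_\omega(M)\Big|\leq\kappa n\big(\kappa n-|\Phi(M)|\big)+O(n), \]
and (c) follows from \eqref{eq:frames}.

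Regard $(f_\omega)$ as one vector in a direct sum of copies of the space of functions of $M$, with $S_\Lambda$ acting on the variable $M$ only. Its squared norm is at most $\kappa^2n^2$. Lemmas \ref{lem:compare} and \ref{lem:heavy} give $\sum_\omega\|P_\eps f_\omega\|_2^2=o(n^2)$. By the Cauchy--Schwarz inequality, the random variable
\[ W(M)=\frac1{(\kappa n)^2}\sum_{\omega\in\Phi_2(M)}\big|(P_\eps f_\omega)(M)\big| \]
therefore satisfies $\E W\to0$.

Now fix $M$, $y$ and $\zeta$. The term of $D(M,M',X,y)$ indexed by $(\xi,\zeta)$ is $|Y|$, where
\[ Y=\frac1{\kappa n}\sum_{\iota\in\Phi(M):\ y\circ\iota=\zeta}u_\iota(M',X) . \]
For $\omega=(\iota_1,\iota_2)\in\mathcal W$ we have
\[ \E\big[u_{\iota_1}(M',X)\,u_{\iota_2}(M',X)\,\big|\,M\big]=(P_\eps f_\omega)(M) . \]
Expanding the square, we get $\E[Y^2\mid M]\leq W(M)+O(1/n)$. This bound does not depend on $y$. The theorem follows on taking square roots and summing over the boundedly many pairs $(\xi,\zeta)$. \qed

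\section{Proof of Theorem \ref{thm:count}}\label{sec:copies}

Choose a finite set of vectors indexed by $A^{V(T_r)}$ such that every nonnegative vector of mass at most $1$ is within distance $\eta$ of one of them. It suffices to fix a vector $\mu$ in this set and to prove the claim for all $x$ with $\|\mu_r(M,x)-\mu\|\leq\eta$. Put
\[ \Omega(M,s)=\{z\colon[n]\to A:\ \|\mu_r(M,z)-\mu\|\leq s\} . \]
Let $\nu_M$ be uniform on $\Omega(M,3\eta)$, or on all colorings if that set is empty. This rule is invariant.

Take $\eps=\eta/(16d|T_r|)$, and let $M'$ and $X$ be as in Theorem \ref{thm:chaos}. Let $\mathcal E$ be the event that the perturbation takes at most $2\eps N$ steps. It is independent of $M$, and it has probability at least $3/4$ for large $n$. Each step changes the partners of at most four half-edges, so on $\mathcal E$ at most $8\eps dn$ vertices are affected. A map that avoids these vertices is a frame of both pairings or of neither. Thus on $\mathcal E$ we have
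\begin{equation}\label{eq:close}
|\Phi(M)\,\triangle\,\Phi(M')|\leq2\cdot8\eps dn\cdot\kappa|T_r|=\eta\kappa n,
\qquad\text{and hence}\qquad\Omega(M,2\eta)\subseteq\Omega(M',3\eta).
\end{equation}

By Theorem \ref{thm:chaos} and Markov's inequality, with high probability $M$ satisfies
\[ \P\big(D(M,M',X,y)>\eta\,\big|\,M\big)\leq1/4\qquad\text{for every }y. \]
Fix such an $M$, any $y$, and any $x\in\Omega(M,\eta)$. With conditional probability at least $1/2$, both $\mathcal E$ and $D\leq\eta$ hold. We claim that in this case $X$ is one of the colorings $x'$ to be counted.

If the inner sums in the definition of $D$ are extended to all of $\Phi(M)$, we obtain
\[ \|\mu_r(M,(X,y))-\mu_r(M',X)\otimes\mu_r(M,y)\| . \]
Each added frame changes the total by at most $2/(\kappa n)$. So by \eqref{eq:close} this norm is at most $3\eta$. Furthermore, $\Omega(M',3\eta)$ contains $x$, so it is nonempty and contains $X$. Therefore $\|\mu_r(M',X)-\mu_r(M,x)\|\leq4\eta$. The two estimates add up to $7\eta$, which proves the claim.

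Finally, \eqref{eq:close} shows that $\P(X=x',\ \mathcal E\mid M)\leq1/|\Omega(M,2\eta)|$ for each $x'$. Hence there are at least $\frac12|\Omega(M,2\eta)|$ suitable colorings $x'$. Every $z$ with $\|\mu_r(z)-\mu_r(x)\|\leq\eta$ belongs to $\Omega(M,2\eta)$, and the proof is complete. \qed

\section{The entropy and the fractional chromatic number}\label{sec:frac}

In this section $G=G_{n,d}$ and $\beta=\alpha(G)/n$. Note that $1/(d+1)\leq\beta\leq1/2$, and that $\beta\to\alpha_d$ in probability \cite{bgt}. We first cover almost all vertices evenly, and then we repair the exceptional set.

\subsection{Almost all vertices}
\begin{lemma}\label{lem:flat}
For every $\gamma>0$, with high probability there is $a\in\VP(G)$ such that $a_v\geq\beta-\gamma$ for all but at most $\gamma n$ vertices $v$.
\end{lemma}
\begin{proof}
Put $\delta=\gamma^2/3$. Suppose that $G$ has the property in Theorem \ref{thm:copies} for $r=1$, $A=\{0,1\}$ and $B=\{0,\delta,2\delta,\dots\}\cap[0,1]$. Since $G$ is simple, every vertex is the center of exactly $\kappa=d!$ frames.

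Let $x$ be the indicator function of a largest independent set. Given weights $w\in[0,1]^n$, round them down to a coloring $y$ with values in $B$, and take $x'$ from Theorem \ref{thm:copies}. Looking at the centers of the frames, we find
\[ \sum_vx'_vy_v\geq\beta\sum_vy_v-\delta n . \]
Under $\mu_1(x)$, the center and a neighbor never both have color $1$. So at most $\delta n$ vertices of $\{x'=1\}$ have a neighbor in this set. Deleting them leaves an independent set $J$ with
\[ \sum_{v\in J}w_v\geq\beta\sum_vw_v-3\delta n . \]
As $w$ was arbitrary, the minimax theorem provides a single $a\in\VP(G)$ with $\sum_vw_v(a_v-\beta)\geq-\gamma^2n$ for all $w\in[0,1]^n$. Taking for $w$ the indicator of $\{v:a_v<\beta-\gamma\}$ gives the lemma.
\end{proof}

\subsection{Small sets}
The next lemma combines a routine first moment bound with a well-known argument about long paths; compare \cite{ggh}.

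\begin{lemma}\label{lem:small}
For every integer $L\geq1$ there is $c>0$ such that the following holds with high probability. If $|U|\leq cn$, $1\leq k\leq L$ and $2k+1\leq g$, then $G[U]$ has a homomorphism to the cycle $C_{2k+1}$.
\end{lemma}
\begin{proof}
Put $\eta=1/(6L)$, and choose $c\leq1/2$ with $e\,2^{d+1}(2c)^{\eta/2}\leq1/2$. We first show that with high probability no set of $s\leq cn$ vertices spans $m=\lfloor(1+\eta)s\rfloor+1$ edges. We may assume $2m\leq ds$. In the pairing model, choose the set and one half-edge from each of the $m$ edges, and reveal their partners one by one. The expected number of such sets is at most
\[ \binom ns2^{ds}\Big(\frac{2s}n\Big)^m\leq\big(e\,2^{d+1}\big)^s\Big(\frac{2s}n\Big)^{m-s}\leq2^{-s}\sqrt{\frac{2s}n}, \]
where we used $m-s\geq(1+\eta s)/2$. The sum over $s$ tends to $0$.

Suppose now that $G[U]$ has no homomorphism to $C_{2k+1}$, and take a minimal subgraph without one. Say it has $s$ vertices and $t$ edges, so that $t\leq(1+\eta)s$. It is connected and has minimum degree at least $2$. It is not a cycle, because even cycles and odd cycles of length at least $2k+1$ map to $C_{2k+1}$. Hence its edges split into \emph{threads}: paths, possibly closed, whose ends have degree at least $3$ and whose inner vertices have degree $2$. The number of threads is
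\[ \frac12\sum_{\deg v\geq3}\deg v\ \leq\ \frac32\sum_v(\deg v-2)=3(t-s)\leq3\eta t . \]
So some thread has length at least $2L\geq2k$. Delete its inner vertices and map the remaining graph to $C_{2k+1}$, using minimality. Any two vertices of $C_{2k+1}$, equal or not, are joined by a walk of every length at least $2k$. The map therefore extends along the thread, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
(i) The lower bound is in \eqref{eq:chain}. For the upper bound, let $0<\gamma<1/(d+1)$ and take $a$ from Lemma \ref{lem:flat}. A proper coloring with $d+1$ colors shows that the constant $1/(d+1)$ belongs to $\VP(G)$. Using the point $(1-\gamma)a+\gamma/(d+1)$ in \eqref{eq:vp}, we get
\begin{equation}\label{eq:mix}
H(G)\leq-\log\big((1-\gamma)(\beta-\gamma)\big)+\gamma\log\frac{d+1}\gamma .
\end{equation}
Now let $\gamma\to0$.

(ii) Put $b=\min\{\beta,(g-1)/(2g)\}$, where the second term is read as $1/2$ if $G$ is bipartite. Clearly $1/\chif(G)\leq b$. Fix a large integer $L$, take $c$ from Lemma \ref{lem:small}, and choose a positive $\gamma\leq\min\{1/L,\,c/d^{L+1}\}$.

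By Lemma \ref{lem:flat}, there are a set $Z$ of at most $\gamma n$ vertices and a random independent set $J_1$ that contains each vertex outside $Z$ with probability at least $\beta-\gamma\geq b-1/L$. Let $U$ be the set of vertices within distance $L$ of $Z$. Then $|U|\leq cn$. By Lemma \ref{lem:small}, $G[U]$ maps to $C_{2k+1}$ for $k=\min\{L,(g-1)/2\}$. Pulling back a uniformly random largest independent set of this cycle, we obtain a random independent set $J_2\subseteq U$ that contains each vertex of $U$ with probability $k/(2k+1)\geq b-1/L$.

Choose $\ell\in\{1,\dots,L\}$ uniformly and independently of $J_1,J_2$, and let
\[ J=\{v\in J_1:\ \dist(v,Z)>\ell\}\ \cup\ \{v\in J_2:\ \dist(v,Z)<\ell\} . \]
No edge joins the two parts, so $J$ is independent. Every vertex lies in $J$ with probability at least $(1-1/L)(b-1/L)\geq b-2/L$. Hence $b-2/L\leq1/\chif(G)\leq b$ with high probability. Since $L$ is arbitrary and $b\geq1/(d+1)$, part (ii) follows.

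For the last assertion we use the first moment bound of Bollob\'as \cite{bollobas}. The expected number of independent sets of size $\lceil n/3\rceil$ is $e^{(\psi+o(1))n}$, where
\[ \psi=\log3-\tfrac23\log2+d\big(\tfrac23\log\tfrac23+\tfrac16\log3\big)<0.637-0.087\,d . \]
For $d\geq8$ this is negative, so $1/\alpha_d\geq3\geq2+2/(g-1)$. \qed

\section{Examples}\label{sec:examples}

\subsection{Graphings}
A sequence of graphs converges \emph{locally-globally} if, for all $r$ and $A$, the set of local statistics of its $A$-colorings converges in the Hausdorff metric. Hatami, Lov\'asz and Szegedy \cite{hls} showed that every bounded-degree sequence has a convergent subsequence. They also showed that the limit is represented by a graphing $\mathbf G$ on a probability space $(\Omega,\pi)$: the limit sets $\mathcal Q_{r,A}$ are the closures of the sets of statistics of its measurable colorings. We do not prove that random regular graphs converge in this sense. We can show, however, that all their limit points have the same entropy.

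Let $\Ic$ be the system of measurable independent sets of $\mathbf G$. Its entropy $H(\Ic,\pi)$ is the exponential growth rate, as $\ell\to\infty$, of the number of products $J_1\times\dots\times J_\ell$ with $J_i\in\Ic$ needed to cover a fixed proportion $p\in(0,1)$ of $\Omega^\ell$. We use the following bounds from \cite[Section 2.3]{hnb}, valid for every $p$. The upper rate is at most $\int-\log a\,\mathrm d\pi$ for every finite convex combination $a$ of indicators of sets in $\Ic$. The lower rate is at least $\int-\log b\,\mathrm d\pi$ whenever $0<b\leq1$ and $\int_J(1/b)\,\mathrm d\pi\leq1$ for all $J\in\Ic$.

\begin{corollary}\label{cor:graphing}
Sample $G_{n,d}$ independently for each $n$. Almost surely, every local-global limit $\mathbf G$ of a subsequence has the following properties.
\begin{enumerate}[(i)]
\item If $\mu\in\mathcal Q_{r,A}$ and $\mu'\in\mathcal Q_{r,B}$, then $\mu\otimes\mu'\in\mathcal Q_{r,A\times B}$.
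\item The entropy $H(\Ic,\pi)$ exists and equals $\log(1/\alpha_d)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The quantities $\alpha(G(M))/n$, $|\Phi(M)|/(\kappa n)$ and
\[ \max_{x,y}\min_{x'}\|\mu_r(x',y)-\mu_r(x)\otimes\mu_r(y)\| \]
change by $O(1/n)$ when two pairs of $M$ are switched. By the martingale inequality for pairings \cite[Theorem 2.19]{wormald}, each deviates from its mean by a fixed amount with exponentially small probability. By (P1) and the Borel--Cantelli lemma they converge almost surely along our sequence, to $\alpha_d$, $1$ and $0$ respectively. This gives (i).

The statistics of a set $J\in\Ic$ are approximated by vertex sets that become independent after deleting $o(n)$ vertices. So $\pi(J)\leq\alpha_d$, and the constant function $b=\alpha_d$ gives the lower bound in (ii).

Let $\mu\in\mathcal Q_{1,\{0,1\}}$ be a limit point of the statistics of largest independent sets. By (i), there are $k$ measurable sets whose joint statistics are arbitrarily close to $\mu^{\otimes k}$. Delete from each set the points that have a neighbor in it. We obtain $J_1,\dots,J_k\in\Ic$ whose indicators have a joint law arbitrarily close to that of independent Bernoulli$(\alpha_d)$ variables. For large $k$, their average is at least $\alpha_d-\gamma$ outside a set of measure $\gamma$. The graphing has a Borel proper coloring with $d+1$ colors \cite{kst}, so we conclude as in \eqref{eq:mix}.
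\end{proof}

\subsection{Typical processes}
Let $\mu$ be an automorphism-invariant random coloring of the $d$-regular tree with finitely many colors. Let $Z(\mu;r,\eta)$ be the number of colorings of $G_{n,d}$ whose statistics are within $\eta$ of the marginal of $\mu$ on $T_r$. We say that $\mu$ is \emph{typical} along a sequence of values of $n$ if, for all $r$ and $\eta$, this number is positive with high probability along the sequence; compare \cite{bs}.

\begin{corollary}
Fix $r$, $\eta>0$ and two finite sets of colors. With high probability, all invariant processes $\mu,\mu'$ with these colors satisfy
\[ \tfrac12\,Z(\mu;r,\eta)\,Z(\mu';r,\eta)\ \leq\ Z(\mu\otimes\mu';r,16\eta)\ \leq\ Z(\mu;r,16\eta)\,Z(\mu';r,16\eta) . \]
In particular, if $\mu$ and $\mu'$ are typical along the same sequence, then so is their independent product.
\end{corollary}
\begin{proof}
The upper bound follows by taking marginals. For the lower bound we may assume that $Z(\mu;r,\eta)$ counts some coloring $x$. All colorings that it counts have statistics within $2\eta$ of $\mu_r(x)$. Apply Theorem \ref{thm:count}, with $2\eta$ in place of $\eta$, to $x$ and to each $y$ counted by $Z(\mu';r,\eta)$. The resulting pairs $(x',y)$ have statistics within $14\eta+2\eta$ of the marginal of $\mu\otimes\mu'$.
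\end{proof}

Thus the growth rates that define sofic entropy add up under products on random regular graphs, along any sequence on which these rates exist.

\subsection{Gibbs measures}
\begin{example}
Let $\nu_M$ be the hard-core measure of $G(M)$ at any fugacity, or the uniform distribution on its largest independent sets. Let $M'$ be the $\eps$-perturbation of $M$. Given the two pairings, draw $I$ from $\nu_M$ and $I'$ from $\nu_{M'}$ independently. Theorem \ref{thm:chaos} with $r=0$ shows that
\[ \frac{|I\cap I'|}n-\frac{|I|}n\cdot\frac{|I'|}n\longrightarrow0\qquad\text{in probability}, \]
however small the fixed $\eps>0$ is. The same argument applies to the Ising and Potts models at every temperature, to maximum cuts, and to minimum bisections.
\end{example}

Regularity entered Lemma \ref{lem:heavy} through the fact that every clean double frame has the same distribution of types. In a sparse Erd\H os--R\'enyi graph the local neighborhoods differ, and one cannot expect the minimizer in \eqref{eq:vp} to be nearly constant. We leave the following problem open.

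\begin{question}
For fixed $c>0$, does the entropy $H(G(n,c/n))$ always converge in probability?
\end{question}

\begin{thebibliography}{99}

\bibitem{austin} T.~Austin. Additivity properties of sofic entropy and measures on model spaces. \emph{Forum Math. Sigma}, 4:e25, 2016.

\bibitem{bbs} \'A.~Backhausz, C.~Bordenave, and B.~Szegedy. Typicality and entropy of processes on infinite trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 58:1959--1980, 2022.

\bibitem{bs} \'A.~Backhausz and B.~Szegedy. On large-girth regular graphs and random processes on trees. \emph{Random Structures Algorithms}, 53:389--416, 2018.

\bibitem{bgt} M.~Bayati, D.~Gamarnik, and P.~Tetali. Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. \emph{Ann. Probab.}, 41:4080--4115, 2013.

\bibitem{bernshteyn} A.~Bernshteyn. Borel fractional colorings of Schreier graphs. \emph{Ann. H. Lebesgue}, 5:1151--1160, 2022.

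\bibitem{bollobas} B.~Bollob\'as. The independence ratio of regular graphs. \emph{Proc. Amer. Math. Soc.}, 83:433--436, 1981.

\bibitem{chatterjee} S.~Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.

\bibitem{cks} W.-K. Chen, H.~Kim, and A.~Sen. Disorder chaos in short-range, diluted, and L\'evy spin glasses. Preprint, 2024.

\bibitem{cp} W.-K. Chen and D.~Panchenko. Disorder chaos in some diluted spin glass models. \emph{Ann. Appl. Probab.}, 28:1356--1378, 2018.

\bibitem{ceh} A.~Coja-Oghlan, C.~Efthymiou, and S.~Hetterich. On the chromatic number of random regular graphs. \emph{J. Combin. Theory Ser. B}, 116:367--439, 2016.

\bibitem{splitting} I.~Csisz\'ar, J.~K\"orner, L.~Lov\'asz, K.~Marton, and G.~Simonyi. Entropy splitting for antiblocking corners and perfect graphs. \emph{Combinatorica}, 10:27--40, 1990.

\bibitem{ds} P.~Diaconis and M.~Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete}, 57:159--179, 1981.

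\bibitem{dss} J.~Ding, A.~Sly, and N.~Sun. Maximum independent sets on random regular graphs. \emph{Acta Math.}, 217:263--340, 2016.

\bibitem{eldan} R.~Eldan. A simple approach to chaos for $p$-spin models. \emph{J. Stat. Phys.}, 181:1266--1276, 2020.

\bibitem{fl} A.~Frieze and T.~{\L}uczak. On the independence and chromatic numbers of random regular graphs. \emph{J. Combin. Theory Ser. B}, 54:123--132, 1992.

\bibitem{ggh} A.~Galluccio, L.~Goddyn, and P.~Hell. High-girth graphs avoiding a minor are nearly bipartite. \emph{J. Combin. Theory Ser. B}, 83:1--14, 2001.

\bibitem{hnb} V.~Harangi, X.~Niu, and B.~Bai. Generalizing K\"orner's graph entropy to graphons. arXiv:2208.14899, 2022.

\bibitem{hls} H.~Hatami, L.~Lov\'asz, and B.~Szegedy. Limits of locally--globally convergent graph sequences. \emph{Geom. Funct. Anal.}, 24:269--296, 2014.

\bibitem{kkv} F.~Kardo\v{s}, D.~Kr\'al', and J.~Volec. Fractional colorings of cubic graphs with large girth. \emph{SIAM J. Discrete Math.}, 25:1454--1476, 2011.

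\bibitem{kst} A.~S. Kechris, S.~Solecki, and S.~Todorcevic. Borel chromatic numbers. \emph{Adv. Math.}, 141:1--44, 1999.

\bibitem{korner} J.~K\"orner. Coding of an information source having ambiguous alphabet and the entropy of graphs. In \emph{6th Prague Conference on Information Theory}, pages 411--425, 1973.

\bibitem{rv} M.~Rahman and B.~Vir\'ag. Local algorithms for independent sets are half-optimal. \emph{Ann. Probab.}, 45:1543--1577, 2017.

\bibitem{sagan} B.~E. Sagan. \emph{The Symmetric Group}. Springer, second edition, 2001.

\bibitem{survey} G.~Simonyi. Perfect graphs and graph entropy. An updated survey. In \emph{Perfect Graphs}, pages 293--328. Wiley, 2001.

\bibitem{wormald} N.~C. Wormald. Models of random regular graphs. In \emph{Surveys in Combinatorics, 1999}, pages 239--298. Cambridge University Press, 1999.

\end{thebibliography}

\end{document}
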